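# Power-saving counts of integral points on affine homogeneous varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gorodnik, Oh and Shah counted integral points in cones on symmetric varieties, without an error term. We obtain power-saving estimates without symmetry, for every reductive stabilizer of finite covolume whose real points contain a nontrivial unipotent element. The only obstruction to a power saving in all semialgebraic sets is a large strip $\{0<f<1\}$, where $f$ is an integer polynomial of bounded degree. For maximal stabilizers the estimate holds in every semialgebraic cone. The main tool is a polynomial rate of equidistribution for translates of a closed orbit. It allows noncompact quotients, arbitrary centralizers and arbitrary intermediate subgroups.

## 1. Introduction

### 1.1. Setting

Let $\mathbf G$ be a simply connected, almost $\mathbb Q$-simple group with $G=\mathbf G(\mathbb R)$ noncompact. Let $\Gamma$ be a congruence subgroup. All representations are defined over $\mathbb Q$ and come with a norm and a $\Gamma$-invariant rational lattice.

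Let $W$ be a representation, and let $v_0\in W_{\mathbb Z}$ have a Zariski closed orbit of dimension $d>0$. Its stabilizer $\mathbf H$ is reductive. We assume throughout that $\mathbf H^\circ$ has no nontrivial $\mathbb Q$-characters. Put $H=\mathbf H^\circ(\mathbb R)$ and $V=Gv_0$.

The integral points of $V$ form finitely many $\Gamma$-orbits, so we study
$$N(D)=\#(\Gamma v_0\cap D).$$
Let $m$ and $\mu_H$ be the invariant probability measures on $X=G/\Gamma$ and $H\Gamma/\Gamma$. Normalize the invariant measure on $V$ so that $\operatorname{vol}D$ is the $m$-average of $\#(g\Gamma v_0\cap D)$. For $D\subset W$, $\operatorname{vol}D$ means $\operatorname{vol}(D\cap V)$.

Write $B_T=\{\|x\|<T\}$ and $\theta(x)=x/\|x\|$. The boundary $V^\infty$ is the set of limits of $\theta(x)$ as $x\to\infty$ in $V$. For a cone $\mathcal C$, let $\mathcal C^\eta$ be the cone of vectors whose direction is at distance less than $\eta$ from a direction in $\mathcal C$. Put
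$$a(\mathcal C)=\lim_{\eta\to0}\ \limsup_{T\to\infty}\frac{\log\operatorname{vol}(\mathcal C^\eta\cap B_T)}{\log T}.$$

### 1.2. Previous results

For symmetric $\mathbf H$, the count in balls is due to Duke–Rudnick–Sarnak [DRS] and Eskin–McMullen [EM]. For symmetric $\mathbf H$ and irreducible $W$, Gorodnik, Oh and Shah [GOS] proved
$$N(\mathcal C\cap B_T)\sim\operatorname{vol}(\mathcal C\cap B_T)\sim cT^{a}(\log T)^{b-1}$$
for their admissible generic cones. By their volume asymptotics, $a=a(\mathcal C)$ for these cones. Still in the symmetric case, Benoist–Oh [BO] and Gorodnik–Nevo [GN] obtained power savings for balls, certain sectors and effectively well-rounded families. See [KSS] for wavefront spherical spaces.

For general $\mathbf H$, Eskin, Mozes and Shah [EMS] proved asymptotics under a non-focusing hypothesis. Zhang [Z1, Z2] treated all equivariant heights when $\mathbf H$ contains the identity component of its centralizer, and specially chosen heights in further cases. These works use Ratner's theorems and give no rate. Sarkar [Sa] obtained rates for tori in certain groups of rank at most two, including $3\times3$ matrices with a given characteristic polynomial.

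Polynomial equidistribution of closed semisimple orbits is known for a fixed acting group [EMV, Wi], which does not cover large translates. Translates are covered when the semisimple subgroup is maximal over $\overline{\mathbb Q}$ [EMMV], and when the quotient is compact [ELMW].

### 1.3. New results

Our basic hypothesis is:

**(U)** $H$ contains a nontrivial unipotent element.

Equivalently, the semisimple part of $H$ is noncompact.

**Theorem 1 (cones).** *Suppose that either*

* *(a) (U) holds and $\mathbf H^\circ$ is maximal among proper connected $\mathbb Q$-subgroups of $\mathbf G$, or*
* *(b) $\mathbf H$ is symmetric.*

*There is $\delta>0$ such that, for every semialgebraic cone $\mathcal C$ whose closure meets $V^\infty$, we have $a(\mathcal C)>0$ and*
$$N(\mathcal C\cap B_T)=\operatorname{vol}(\mathcal C\cap B_T)+O(T^{a(\mathcal C)-\delta}).$$
*If the norm is semialgebraic, this equals $T^{a(\mathcal C)}\Pi(\log T)+O(T^{a(\mathcal C)-\delta'})$ for a polynomial $\Pi$ and some $\delta'>0$.*

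*Moreover, for every $\xi\in V^\infty$ and all large $T$, some $x\in\Gamma v_0\cap B_T$ satisfies $\|\theta(x)-\xi\|\le T^{-\delta}$.*

The polynomial $\Pi$ is nonzero for $\mathcal C=W$ and for the semialgebraic admissible generic cones of [GOS]. It is also nonzero for $\mathcal C^\eta$ for all but countably many $\eta$, since the growth exponent is monotone in $\eta$.

The next theorem drops maximality. A semialgebraic set has *complexity at most $k$* if it is a Boolean combination of at most $k$ real polynomial inequalities of degree at most $k$. If $f$ is an integer polynomial on $W$, the strip $\{0<f<1\}$ contains no integral point. In the spirit of Khinchin's flatness theorem, such strips are the only obstruction.

**Theorem 2 (arbitrary stabilizers).** *Assume (U) and that $\mathbf H$ is connected. There are $\ell,C,\delta>0$ with the following property. Fix a cone $\mathcal C$ and $\eta>0$. Put $V_T=V\cap\mathcal C^\eta\cap B_{CT}$ and*
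$$\omega(T)=\sup_f\frac{\operatorname{vol}\{x\in V_T:0<f(x)<1\}}{\operatorname{vol}V_T},$$
*where $f$ runs over integer polynomials of degree at most $\ell$. Then, for $T\ge2$ and every nonempty semialgebraic $D\subset V\cap\mathcal C\cap B_T$ of complexity at most $k$,*
$$|N(D)-\operatorname{vol}D|\ll_{k,\eta}\big(\omega(T)(\log T)^d\big)^{\delta}\operatorname{vol}V_T .$$
*In particular, for $\mathcal C=W$ the following are equivalent:*

1. *$\omega(T)\ll T^{-\delta_1}$ for some $\delta_1>0$.*
2. *For some $\delta_2>0$ and every $k$, we have $N(D)=\operatorname{vol}D+O_k(T^{-\delta_2}\operatorname{vol}B_T)$ for all semialgebraic $D\subset V\cap B_T$ of complexity at most $k$.*

Here is an application. The variety is not symmetric when $n\ge3$.

**Corollary 3.** *Let $P\in\mathbb Z[x]$ be monic and irreducible of degree $n\ge2$, with all roots real. Let $k\ge2$ and $a=k^2n(n-1)/2$. For the Frobenius norm there are $c,\delta>0$ such that*
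$$\#\{A\in M_{nk}(\mathbb Z):P(A)=0,\ \|A\|<T\}=cT^a+O(T^{a-\delta}).$$

To state the dynamical result, let $\lambda(\Lambda)$ be the length of a shortest nonzero vector in a discrete group $\Lambda$. For a subgroup $J\subset G$ and a representation $E$, put
$$c_J(g,E)=\lambda(gE_{\mathbb Z}^J),$$
where $E^J_{\mathbb Z}$ is the group of $J$-fixed lattice vectors.

**Theorem 4 (translates).** *Assume (U). There are $\kappa>0$ and a representation $E$ with $E^G=0$ such that, for all $g\in G$ and all bounded Lipschitz $\varphi$ on $X$,*
$$|(g\mu_H)(\varphi)-m(\varphi)|\ll\|\varphi\|_{\rm Lip}\;c_H(g,E)^{-\kappa}.$$

The proof gives no numerical values for the exponents. Non-symmetric stabilizers that fail (U), such as tori, are not covered.

The proof of Theorem 4 follows the scheme of [EMV, EMMV], which goes back to Ratner: generic points, polynomial drift at a $p$-adic place, and a closing argument. We carry it out over a $p$-adic version of Robinson's field of asymptotic numbers. There, approximate invariance defines an exact Lie algebra, and the closing argument reduces to Borel density. The passage to counting follows [DRS, EM], with resolution of singularities used as in [CT, Z1].

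Below, $A$ denotes large exponents and $\alpha,\kappa,\delta$ small positive ones. They may change from line to line.

## 2. Short vectors

We use Kleinbock–Margulis nondivergence in the following form.

**Lemma 2.1.** *Let $U$ be a connected open subset of a Euclidean space, and let $Q\subset U$ be compact with nonempty interior. Let $\mathcal K$ be a set of nonzero analytic functions that is compact in $C^\infty(U)$. Let $h(x):\mathbb R^k\to\mathbb R^N$ be injective linear maps depending analytically on $x\in U$.*

*Suppose that, for all independent $v_1,\dots,v_j\in\mathbb Z^k$, the coordinates of $h(x)v_1\wedge\dots\wedge h(x)v_j$ lie in $\mathbb R\mathcal K$, and the supremum of its norm on $Q$ is at least $\rho^j$. Then*
$$|\{x\in Q:\lambda(h(x)\mathbb Z^k)\le M\}|\ll(M/\rho)^\alpha,$$
*with constants independent of $h,\rho,M$.*

*Proof.* By [BKM, Proposition 3.4], the members of $\mathcal K$ are uniformly $(C,\alpha)$-good near each point of $U$. By compactness and analyticity, their suprema on $Q$ and on any fixed small ball are comparable. Cover $Q$ by small balls and apply [KM, Theorem 5.2] to a constant multiple of $\rho^{-1}(h^{t}h)^{1/2}$. ∎

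In the rest of this section and in Section 3, assume (U). Choose an almost $\mathbb Q$-simple normal subgroup $\mathbf L$ of $\mathbf H^\circ$ such that $L=\mathbf L(\mathbb R)^\circ$ is noncompact. Let $\mu_L$ be the invariant probability measure on $L\Gamma/\Gamma$. Since $\mathbf G$ is almost $\mathbb Q$-simple, it acts trivially on any representation on which $L$ does.

For an integer $q\ge1$, define
$$\Lambda_q(E)=E_{\mathbb Z}^L+qE_{\mathbb Z}.$$
This lattice is invariant under $\Gamma\cap H$. Let $E^\sharp$ be the quotient of the exterior algebra $\bigwedge(\bigwedge E)$ by its $G$-fixed vectors, with the induced lattice.

**Lemma 2.2.** *Let $J$ be $L$ or $H$, and suppose $E^G=0$. If $c=c_J(g,E^\sharp)\ge1$, then for all $q\ge 1$ and $M>0$,*
$$\mu_J\{h\Gamma:h\in J,\ \lambda(gh\Lambda_q(E))\le M\}\ll M^\alpha\min(c,q)^{-\kappa}.$$

*Proof.* We first prove a statement valid in any representation.

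$(*)$ *If $v_1,\dots,v_j\in\Lambda_q$ are independent and $w=v_1\wedge\dots\wedge v_j$ is $G$-fixed, then either $G$ acts trivially on their span, or $\|w\|\gg q$.*

The span is a $G$-submodule. Let $\pi$ be the $L$-equivariant projection whose kernel is the space of $L$-fixed vectors, and choose $n_0$ so that $n_0\pi$ is integral. Then $n_0\pi v_i$ is divisible by $q$. If $G$ acts nontrivially on the span, then $\pi$ acts on it with integer trace $\tau\in[1,j]$. The vector
$$n_0\tau w=\sum_i v_1\wedge\dots\wedge n_0\pi v_i\wedge\dots\wedge v_j$$
is divisible by $q$. This proves $(*)$.

Fix a small closed coordinate ball $B\subset J$ around $1$. Take independent $v_i\in\Lambda_q(E)$, let $w$ be their wedge, and put $M_0=\sup_{h\in B}\|ghw\|$. We claim that
$$M_0\gg\min(c,q)^{1/\dim\bigwedge E}.\tag{2.1}$$

Let $\mathbf J$ be the Zariski closure of $J$. Both $B$ and $\mathbf J(\mathbb Q)$ are Zariski dense in it. Fix a finite set $\Sigma\subset\mathbf J(\mathbb Q)$ spanning the same subspace of $\operatorname{End}(\bigwedge E)$ as $B$, and let $n_1$ clear its denominators. For $\gamma\in\Sigma$ we have $\|g\gamma w\|\ll M_0$. Also $n_1\gamma w\in\Lambda_q(\bigwedge E)$, because $\mathbf J$ normalizes $\mathbf L$.

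Choose a basis of $\operatorname{span}(Jw)$ among the vectors $n_1\gamma w$. Let $r$ be its size and $w'$ its wedge. Then $\|gw'\|\ll M_0^r$. The vector $w'$ is $J$-fixed, since $\mathbf J$ has no $\mathbb Q$-characters.

If $w'$ is not $G$-fixed, then $c\ll M_0^r$. If it is $G$-fixed, $(*)$ shows that either $q\ll\|w'\|\ll M_0^r$, or $w$ is $G$-fixed. In the last case, $(*)$ and $E^G=0$ give $M_0=\|w\|\gg q$. This proves (2.1).

Lemma 2.1 now gives the required bound with $\mu_J$ replaced by $\psi\mu_J$, the image of normalized Lebesgue measure on $B$. Since $c_J(gh_0,E^\sharp)=c$ for $h_0\in J$, the same bound holds for every $J$-translate of $\psi$. The closed convex hull of these translates in $L^2(\mu_J)$ has a unique element of least norm. That element is invariant, so it is the constant $1$. The lemma follows. ∎

## 3. Equidistribution of translates

Fix a faithful representation $E$ with $E^G=0$ that contains $\bigwedge\mathfrak g/(\bigwedge\mathfrak g)^G$. We regard $\mathbf G$ as a subgroup of $\mathrm{GL}(E)$. Lipschitz norms include the supremum norm, and
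$$\operatorname{dist}(\nu,\nu')=\sup_{\|f\|_{\rm Lip}\le1}|\nu(f)-\nu'(f)|.$$

**Proposition 3.1.** *There is $A$ such that $R\ge A$ and $c_L(g,E^\sharp)\ge R^A$ imply $\operatorname{dist}(g\mu_L,m)\le1/R$.*

*Deduction of Theorem 4.* The group $\Gamma\cap H$ normalizes $L$, so $\mu_H=\int h\mu_L\,d\mu_H(h\Gamma)$. We may assume $c=c_H(g,E^{\sharp\sharp})\ge1$. For every $q$ we have $c_L(gh,E^\sharp)\ge\lambda(gh\Lambda_q(E^\sharp))$. Apply the proposition, and Lemma 2.2 with $J=H$ and $q\ge c$, to get
$$\operatorname{dist}(g\mu_H,m)\ll M^{-1/A}+M^\alpha c^{-\kappa}.$$
Take $M$ to be a small power of $c$. This proves Theorem 4 with the representation $E^{\sharp\sharp}$. ∎

The rest of this section proves Proposition 3.1.

### 3.1. The $p$-adic extension

Write $\Gamma=\mathbf G(\mathbb Q)\cap K_f$ with $K_f$ compact open in $\mathbf G(\mathbb A_f)$, and take $E_{\mathbb Z}$ to be $K_f$-invariant. Choose an odd prime $p$ at which $\mathbf G$ and $\mathbf L$ split, and for which $K_f=K\times K^p$. Here $K$ is the group of integral points of $G_p=\mathbf G(\mathbb Q_p)$. Put
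$$\tilde\Gamma=\mathbf G(\mathbb Q)\cap K^p,\qquad \tilde X=(G\times G_p)/\tilde\Gamma.$$

Let $L_p\subset G_p$ be the image of the $\mathbb Q_p$-points of the simply connected cover of $\mathbf L$. Let $\tilde m$ and $\tilde\mu$ be the invariant probability measures on $\tilde X$ and on the orbit $(L\times L_p)\tilde\Gamma/\tilde\Gamma$. By strong approximation, $K\backslash\tilde X=X$, and these measures project to $m$ and $\mu_L$. Every point of $\tilde X$ has a representative in $G\times K$. Every point of the orbit has one in $L\times(L_p\cap K)$.

Use operator norms at both places. For $b=(b_\infty,b_p)$, let $|b|$ be the largest norm of $b_\infty^{\pm1}$ and $b_p^{\pm1}$, and put
$$\rho(b)=\max(\|b_\infty-1\|,\|b_p-1\|),\qquad K(\delta)=\{b\in K:\rho(b)\le\delta\}.$$
Define $\|f\|_{\rm Lip}=\sup|f|+\sup|f(bx)-f(x)|/\rho(b)$. For probability measures,
$$\operatorname{dist}(b\nu,b\nu')\le|b|^2\operatorname{dist}(\nu,\nu'),\qquad\operatorname{dist}(b\nu,\nu)\le\rho(b).\tag{3.1}$$

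Choose nonzero nilpotent elements $e_i$ spanning $\mathfrak l(\mathbb Q_p)$. Put $u_i(t)=\exp(te_i)$ and $u=u_1$.

Our only spectral input is the following. Let $\nu$ be $\tilde m$ or $\tilde\mu$. Let $f,f'\in L^2(\nu)$ have mean zero and be invariant under $K(\delta)$ or $L_p\cap K(\delta)$, respectively. Then
$$|\langle f\circ u(t),f'\rangle|\ll\delta^{-A}(1+|t|)^{-\kappa}\|f\|_2\|f'\|_2.\tag{3.2}$$
This is Clozel's property $(\tau)$ [Cl] combined with the matrix coefficient bounds of [CHH]; see [EMMV, §4]. One applies these to the simply connected group, at one simple $p$-adic factor onto which $u$ projects nontrivially.

### 3.2. Generic points

Let $\mu=g\tilde\mu$, where $g\in G$ and $c_L(g,E^\sharp)\ge1$. This measure is $L_p$-invariant and satisfies (3.2) uniformly in $g$.

Let $\tilde X(\delta)$ be the compact set of points whose image $g'\Gamma\in X$ satisfies $\lambda(g'E_{\mathbb Z})\ge\delta$. Lemma 2.2 with $q=1$ gives
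$$\mu(\tilde X\setminus\tilde X(\delta))\ll\delta^\alpha.\tag{3.3}$$

These lattices $g'E_{\mathbb Z}$ have bases of length $O(\delta^{1-\dim E})$. So the injectivity radius on $\tilde X(\delta)$ is $\gg\delta^{\dim E}$. By volume packing, for small $\delta$ we can partition $\tilde X(\delta)$ into at most $\delta^{-A}$ Borel *$\delta$-cells*. Each cell is $K(\delta)$-invariant, and any two of its points differ by some $b$ with $\rho(b)\le\delta$.

For a ball $I\subset\mathbb Q_p$ of radius $|I|\ge1$, let $\nu_{x,I}$ be the distribution of $u(t)x$ for uniform $t\in I$. Put $\Delta_I(x)=\operatorname{dist}(\nu_{x,I},\mu)$. By (3.3),
$$\Delta_I(x)\ll\delta+\delta^\alpha+\sum_{\text{cells }C}|\nu_{x,I}(C)-\mu(C)|.$$
By (3.2), each summand has mean square $O(\delta^{-A}|I|^{-\kappa})$. Take $\delta$ to be a small power of $1/|I|$. Then $\int\Delta_I\,d\mu$ is bounded by a negative power of $|I|$.

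Call the balls of radius $p^{\lfloor j/2\rfloor}$ inside $\{|t|\le p^j\}$ the *$j$-windows*. Let $\Delta_j$ be the average of $\Delta_I$ over these windows. We obtain, for a now fixed $\kappa\in(0,1/2)$,
$$\int\Delta_j\,d\mu\ll p^{-2\kappa j},\qquad\|\Delta_j\|_{\rm Lip}\ll p^{Aj}.\tag{3.4}$$
The second bound follows from $\rho(u(t)bu(-t))\le|u(t)|^2\rho(b)$.

### 3.3. A sequence of counterexamples

Suppose Proposition 3.1 is false. Then there are $R_n\ge n$ and $g_n\in G$ with
$$c_L(g_n,E^\sharp)\ge R_n^{\,n},\qquad\operatorname{dist}(g_n\mu_L,m)>1/R_n.\tag{3.5}$$
Fix a nonprincipal ultrafilter on $\mathbb N$. From now on objects are sequences indexed by $n$, and we suppress the index. Statements hold for almost all $n$ in the sense of the ultrafilter. Exponents and implied constants may depend on the sequences, but not on $n$. Put $\mu=g\tilde\mu$.

A sequence is *moderate* if its size is at most $R^A$ for some $A$. It is *negligible* if its size is at most $R^{-A}$ for every $A$. Define
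$$F=\{\text{moderate sequences in }\mathbb Q_p\}/\{\text{negligible sequences}\}.$$
This is a field, because a non-negligible sequence has size at least $R^{-A}$ for some $A$.

Sequences of rational numbers of moderate height, modulo equality for almost all $n$, form a field $F_0$. It embeds in $F$, since a nonzero rational of height $h$ has $p$-adic size between $1/h$ and $h$.

Let $\mathcal S$ be the set of sequences $b$ in $G\times G_p$ with $|b|$ moderate and $\operatorname{dist}(b\mu,\mu)$ negligible. By (3.1), it is a group. It contains all moderate sequences in $L_p$, and all $b$ with $\rho(b)$ negligible.

#### Step 1. The Lie algebra of invariance

The exponential is an isometry from $\{Y\in\mathfrak g(\mathbb Q_p):\|Y\|\le1/p\}$ onto $K(1/p)$. Call a sequence $Y$ in this ball *invariant* if $\exp Y\in\mathcal S$. Let $\mathfrak s\subset\mathfrak g_F$ be the $F$-span of the invariant sequences. It contains $\mathfrak l_F$.

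If $Y$ is invariant, so is $tY$ for every sequence $t$ in $\mathbb Z_p$. Indeed, approximating $t$ by an integer in $[0,p^k)$ gives
$$\operatorname{dist}(\exp(tY)\mu,\mu)\le p^k\operatorname{dist}(\exp(Y)\mu,\mu)+p^{-k},$$
and we may take $p^k\asymp R^A$ for any $A$.

Let $b\in\mathcal S$. Conjugating $\exp(tY)$ by $b$, with $t$ small but non-negligible, shows that
$$\operatorname{Ad}(b_p)\mathfrak s=\mathfrak s.\tag{3.6}$$
Consequently, for invariant $Y,Y'$ and non-negligible $t\in\mathbb Z_p$, the space $\mathfrak s$ contains
$$t^{-1}(\operatorname{Ad}(\exp tY)Y'-Y')=[Y,Y']+O(|t|).$$
Apply a linear functional vanishing on $\mathfrak s$, and take $|t|\asymp R^{-A}$ with $A$ arbitrarily large. It follows that $[Y,Y']\in\mathfrak s$. Thus $\mathfrak s$ is a Lie algebra. By Weyl's theorem it has an $\mathfrak l_F$-invariant complement $\mathfrak r$.

Choose invariant sequences forming a basis of $\mathfrak s$, and sequences forming a basis of $\mathfrak r$. For almost all $n$ they form a basis of $\mathfrak g(\mathbb Q_p)$, with moderate inverse matrix. Multiply them by a common small non-negligible scalar, so that their norms are at most $1/p$ and the structure constants lie in $p^2\mathbb Z_p$. Let $\mathfrak a$ and $\mathfrak b$ be the $\mathbb Z_p$-spans of the two parts of the basis. Since $\mathfrak s$ is a subalgebra, there is a sequence $q$ of powers of $p$, negligible in $\mathbb Q_p$, with
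$$[\mathfrak a,\mathfrak a]\subset p^2(\mathfrak a+q\mathfrak b).$$

We use a standard consequence of the Campbell–Hausdorff formula. Let $\mathfrak c$ be a lattice in the ball of radius $1/p$ with $[\mathfrak c,\mathfrak c]\subset p^2\mathfrak c$. Then
$$\log(\exp Y\exp Y')=Y+Y'+p\beta(Y,Y'),$$
where $\beta:\mathfrak c\times\mathfrak c\to\mathfrak c$ is $1$-Lipschitz for the norm with unit ball $\mathfrak c$. Hence $\exp\mathfrak c$ is a group. Moreover, for any decomposition $\mathfrak c=\bigoplus\mathfrak c_i$,
$$(Y_i)\mapsto\log\prod\exp Y_i\quad\text{is an isometry of $\mathfrak c$ onto itself.}\tag{3.7}$$

We therefore have compact open subgroups
$$U_0=\exp(\mathfrak a+\mathfrak b)\ \supset\ S=\exp(\mathfrak a+q\mathfrak b)\ \supset\ U_1=\exp(q\mathfrak a+q\mathfrak b).$$
Here $U_1$ is normal in $U_0$, and $U_0\supset K(R^{-A})$ for some $A$.

By (3.7), each element of $S$ is a product of boundedly many factors $\exp(tY)$, with $t\in\mathbb Z_p$ and $Y$ in our basis of $\mathfrak s$, and one factor negligibly close to $1$. Thus every sequence in $S$ belongs to $\mathcal S$. Applying this to a maximizing sequence, we see that
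$$\varepsilon=R^{-n}+\max_{s\in S}\operatorname{dist}(s\mu,\mu)\quad\text{is negligible.}\tag{3.8}$$

Choose $j_0$ so that $p^{j_0}\asymp\varepsilon^{-1/A}$, with $A$ large, and put $\Phi=\sum_{1\le j\le j_0}p^{\kappa j}\Delta_j$. This sum includes every $j$ for which $p^j$ is moderate. By (3.4) and (3.8),
$$\int\!\!\int_S\Phi(sx)\,ds\,d\mu(x)\ll1,$$
where $ds$ is Haar probability measure. So the set
$$\mathcal G=\Big\{x:\int_S\Phi(sx)\,ds\le R\Big\}$$
has $\mu$-measure $1-O(1/R)$.

#### Step 2. Nearby good points differ by an element of $\mathcal S$

**Claim.** *There is $N_0$ such that $x,bx\in\mathcal G$ and $\rho(b)\le R^{-N_0}$ imply $b\in\mathcal S$.*

For large $N_0$ we have $b_p\in U_0$. By (3.7), each element of the finite group $U_0/U_1$ is uniquely of the form $\exp(r)s$, with $r\in\mathfrak b/q\mathfrak b$ and $s\in S/U_1$. It is also uniquely of the form $s\exp(r)$. So the relation
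$$s'b_ps^{-1}\in\exp(\mathfrak b)\,U_1$$
is the graph of a bijection $s\mapsto s'$ of $S/U_1$. Averaging over this graph, and then within cosets, gives related elements $s,s'\in S$ with $\Phi(sx)+\Phi(s'bx)\le2R$.

Put $x_1=sx$, $x_2=s'bx$ and $b'=s'bs^{-1}=(b_\infty,\exp r)$, so that $x_2=b'x_1$. The class of $r$ lies in $\mathfrak r$. Comparing the decompositions of $s'b_p$ and $s'$ by (3.7) gives $\|r\|\le R^{A-N_0}$, where $A$ depends only on our basis. For moderate $p^j$ we have
$$\Delta_j(x_1)+\Delta_j(x_2)\le2Rp^{-\kappa j}.\tag{3.9}$$

Let $d_0=\dim\mathfrak g$ and write
$$r(t)=\operatorname{Ad}(u(t))r=\sum_{i=0}^{d_0}t^ir_i,\qquad r_i=(\operatorname{ad}e_1)^ir/i!.$$
As long as $\|r(t)\|\le1/p$,
$$u(t)x_2=(b_\infty,\exp r(t))\,u(t)x_1.\tag{3.10}$$

*Case 1: $r_1$ is negligible.* Then $r(t)-r$ is negligible, uniformly on any ball of moderate radius. By (3.9) and (3.10),
$$\operatorname{dist}(b'\mu,\mu)\ll Rp^{-\kappa j}+\text{negligible}$$
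for every moderate $p^j$. Hence $b'\in\mathcal S$, and so $b\in\mathcal S$.

*Case 2: $r_1$ is not negligible.* We show that this is impossible for large $N_0$. Let $j$ be maximal with $\max_i\|r_i\|p^{ij}\le1/p$. Then $p^j$ is moderate. Maximality gives
$$p^j\gg R^{(N_0-A)/d_0},\qquad \max_i\|r_i\|p^{ij}\ge p^{-1-d_0}.$$
So the maximum of $\|r(t)\|$ on $|t|\le p^j$ lies in $[c_0,1/p]$, where $c_0>0$ depends only on $p$ and $d_0$. The polynomial $r(t)$ is $p^{-j}$-Lipschitz on this ball. Therefore $\|r(t)\|\ge c_0$ throughout a proportion $\gg1$ of the $j$-windows.

By (3.9), one of these windows $I$ satisfies $\Delta_I(x_1)+\Delta_I(x_2)\ll Rp^{-\kappa j}$. Put $Y=r(t_0)$ for some $t_0\in I$. On $I$ we have $\|r(t)-Y\|\le p^{-j/2}$, so (3.10) gives
$$\operatorname{dist}(\exp(Y)\mu,\mu)\ll R^{1-\kappa(N_0-A)/d_0}+R^{-N_0}.\tag{3.11}$$
The class of $Y$ lies in $\mathfrak r$, since $\mathfrak r$ is $\mathfrak l_F$-invariant and $t_0$ is moderate. Thus $Y$ is negligibly close to $\mathbb Q_p\mathfrak b$.

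Now consider the following sequence, which does not depend on $x$, $b$ or $N_0$:
$$\zeta=\min_{c_0\le\|Y'\|\le1/p}\Big(\operatorname{dist}(\exp(Y')\mu,\mu)+\inf_{Y''\in\mathbb Q_p\mathfrak b}\|Y'-Y''\|\Big).$$
If $\zeta$ were negligible, its minimizers would give a nonzero element of $\mathfrak s\cap\mathfrak r$. So $\zeta\ge R^{-A_1}$ for some fixed $A_1$. This contradicts (3.11) for large $N_0$, and proves the claim.

#### Step 3. Closing: $\mathfrak s=\mathfrak g_F$

We first choose a point outside two countable families of exceptional sets.

*Non-recurrent points.* Use the $R^{-N_0}$-cells, and let $M$ be $\lceil R\rceil$ times their number. For each integer $j\ge1$, choose $t_1,\dots,t_M\in\mathbb Q_p$ of uniformly moderate size with $|t_l-t_{l'}|\ge R^j$ for $l\ne l'$. Let $\mathcal E_{ij}$ be the set of $x\in\mathcal G\cap\tilde X(R^{-N_0})$ such that no point $u_i(t_l-t_{l'})x$, with $l\neq l'$, lies both in $\mathcal G$ and in the cell of $x$. For each cell $C$, the $M$ sets $u_i(t_l)(\mathcal E_{ij}\cap C)$ are disjoint. Hence $\mu(\mathcal E_{ij})\le1/R$.

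*Points with a short congruent vector.* For each integer $a\ge1$, Lemma 2.2 and (3.5) give a moderate integer $q_a$, a power of $p$, with the following property. The set $\mathcal E_a$ of points lying over some $gh\Gamma$, with $h\in L$ and
$$\lambda(gh\Lambda_{q_a}(E))\le R^a,$$
has measure $O(1/R)$.

By (3.3), fix $\delta_0>0$, independent of $n$, with $\mu(\tilde X(\delta_0))\ge1/2$. Enumerate the exceptional sets. For each $n$, discard as many initial members of the list as possible, at most $n$, while keeping their total measure below $1/4$. We obtain a sequence $x\in\mathcal G\cap\tilde X(\delta_0)$, on the orbit supporting $\mu$, that avoids each exceptional set for almost all $n$. Write $x=y\tilde\Gamma$, with $y$ in a fixed compact subset of $G\times K$.

For each $i,j$ there is a moderate $t=t_{ij}$ with $|t|\ge R^j$ and
$$u_i(t)y=b\,y\,\gamma_{ij},\qquad\gamma_{ij}\in\tilde\Gamma,\quad\rho(b)\le R^{-N_0}.\tag{3.12}$$
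Step 2 gives $b\in\mathcal S$, so $y\gamma_{ij}y^{-1}\in\mathcal S$.

The entries of $\gamma_{ij}^{\pm1}$ lie in $\mathbb Z[1/p]$ and have moderate $p$-adic size. Their real size is bounded uniformly in $i,j$. Thus $\gamma_{ij}\in\mathbf G(F_0)$. Let $\mathbf M$ be the Zariski closure over $F_0$ of the group generated by all the $\gamma_{ij}$. Since $\|\gamma_{ij}\|_p\gg R^j$, that group is infinite, and $\dim\mathbf M>0$.

Suppose that $\mathfrak s\ne\mathfrak g_F$. The ideal generated by $\mathfrak l$ is all of $\mathfrak g$, so $\mathfrak s$ is not an ideal. By (3.6), each $\gamma_{ij}$ normalizes $\operatorname{Ad}(y_p^{-1})\mathfrak s$. Zariski closure commutes with field extension, so $\mathbf M$ normalizes it too. Hence $\dim\mathbf M<\dim\mathbf G$.

Take the wedge of an $F_0$-basis of $\operatorname{Lie}\mathbf M$. For almost all $n$ it represents a nonzero proper rational subspace of $\mathfrak g$, so it is not $G$-fixed. Project it to $E$ and clear denominators. This gives a sequence $v\in E_{\mathbb Z}\setminus\{0\}$ of moderate real norm that is an eigenvector of each $\gamma_{ij}$.

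The eigenvalue $\chi$ is rational and is a unit of $\mathbb Z[1/p]$. Therefore $|\chi|_p=|\chi|_\infty^{-1}\ll1$. By (3.12),
$$\|u_i(t_{ij})y_pv\|_p=\|\chi b_py_pv\|_p\ll1,$$
uniformly in $j$. A nonconstant polynomial over $F$ cannot be bounded at points of size at least $R^j$ for every $j$. So $t\mapsto u_i(t)y_pv$ is constant over $F$, and $e_iy_pv$ is negligible for all $i$. In other words, $y_pv$ is negligibly close to $E_{\mathbb Z}^L\otimes\mathbb Q_p$.

Write $y=(gh,h_p)\gamma$ with $h\in L$, $h_p\in L_p\cap K$ and $\gamma\in\tilde\Gamma$. Then $\gamma=h_p^{-1}y_p\in K$, so $\gamma\in\Gamma$. Put $v'=\gamma v\in E_{\mathbb Z}\setminus\{0\}$.

The vector $v'=h_p^{-1}y_pv$ is also negligibly close to $E_{\mathbb Z}^L\otimes\mathbb Q_p$. So for each $a$, its image in $E_{\mathbb Z}/E_{\mathbb Z}^L$ is divisible by $q_a$. That is, $v'\in\Lambda_{q_a}(E)$. On the other hand, $ghv'=y_\infty v$ has moderate real norm. Hence $x\in\mathcal E_a$ for some $a$, a contradiction. Therefore $\mathfrak s=\mathfrak g_F$.

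#### Step 4. Conclusion

Now $\mathfrak b=0$, so $S\supset K(R^{-A})$. By (3.5) there is a $K$-invariant function $\varphi$ on $\tilde X$ with
$$\|\varphi\|_{\rm Lip}\ll1,\qquad \tilde m(\varphi)=0,\qquad|\mu(\varphi)|>1/R.$$
For moderate $t$, put $\psi(x)=\int_S\varphi(u(t)sx)\,ds$. By (3.1) and (3.8), $\mu(\psi)-\mu(\varphi)$ is negligible. The function $\psi$ is $S$-invariant, bounded, and $O(1)$-Lipschitz along $G$. By (3.2) for $\tilde m$,
$$\|\psi\|_2^2=\langle\varphi\circ u(t),\psi\rangle\ll R^A|t|^{-\kappa}.$$

Suppose $|\psi(x)|>R^{-2}$ at some $x\in\tilde X(R^{-2/\alpha})$. Then $|\psi|>R^{-2}/2$ on a set of $\tilde m$-measure at least $R^{-A}$, with $A$ independent of $t$. This is impossible when $|t|$ is a sufficiently large power of $R$. For such $t$, (3.3) gives $|\mu(\psi)|\ll R^{-2}$. This contradicts $|\mu(\varphi)|>1/R$ and proves Proposition 3.1. ∎

## 4. Counting in boxes

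This section does not use (U). Let $\mathbf Z=\mathbf G/\mathbf H^\circ$, with base point $z_0$, and put $Z=Gz_0$. This is a connected component of $\mathbf Z(\mathbb R)$. The map $\Gamma z_0\to\Gamma v_0$ has finite fibres of constant size. So it suffices to count in $Z$, where we define $N$ and $\operatorname{vol}$ in the same way. We write $\|z\|$ and $\theta(z)$ for the norm and direction of the image of $z$ in $W$.

### 4.1. The boxes

By equivariant resolution [Ko, Chapter 3], $\mathbf Z$ has a smooth projective equivariant compactification with simple normal crossing boundary. We may arrange that the finite map $\mathbf Z\to W$ extends to a morphism into the projective completion of $W$.

Near each real point choose real regular functions $x_1,\dots,x_d$ that are holomorphic coordinates on a neighbourhood of the closed unit polydisc. Arrange that the boundary is $x_1\cdots x_s=0$, where $0\le s\le d$. In such a chart:

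* The map to $W$ is $x_1^{-m_1}\cdots x_s^{-m_s}v(x)$, where $m_i\ge1$ and $v$ is holomorphic and nowhere zero.
* The invariant volume form is a Laurent monomial in $x_1,\dots,x_s$ times a nowhere zero holomorphic form.
* The vector fields of $\mathfrak g$ are tangent to the boundary. So they are holomorphic combinations of $x_i\partial_i$ for $i\le s$ and $\partial_i$ for $i>s$.

Fix a small $r\le1/8$ and substitute $x_i=\sigma_iy_i$. Here $\sigma_i=\pm2^{-k_i}r$ with integers $k_i\ge0$ for $i\le s$, and $\sigma_i=r$ for $i>s$. A *box* $\mathcal B$ and its enlargement $\mathcal B^*$ are given by
$$y\in[1,2]^s\times[-1,1]^{d-s},\qquad y\in[\tfrac12,3]^s\times[-2,2]^{d-s}.$$
By compactness, the boxes of finitely many charts cover $Z$. We keep those lying in $Z$. Put $t(\mathcal B)=\max_{\mathcal B}\|z\|$. The description of the charts gives the following, uniformly over all boxes.

**(B1)** On $\mathcal B^*$ we have $\|z\|\asymp t(\mathcal B)$. There are $O((\log T)^d)$ boxes with $t(\mathcal B)\le T$, and the boxes have bounded overlap.

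**(B2)** In the coordinates $y$ on $\mathcal B^*$, the density of $\operatorname{vol}$ is $\asymp\operatorname{vol}\mathcal B$, the map $\theta$ is $O(1)$-Lipschitz, and the vector fields of $\mathfrak g$ are bounded.

It follows that the boxes meeting $\mathcal C\cap B_T$ satisfy, for a fixed $C$,
$$\operatorname{vol}\mathcal B\ll_\eta\operatorname{vol}(\mathcal B\cap\mathcal C^\eta\cap B_{CT}),\qquad\sum\operatorname{vol}\mathcal B\ll_\eta\operatorname{vol}(\mathcal C^\eta\cap B_{CT}).\tag{4.1}$$

**Lemma 4.1.** *Fix a chart and a finite-dimensional space of real regular functions on $\mathbf Z$. Express these functions in the coordinates $y$ of all boxes of the chart. The resulting functions lie in $\mathbb R\mathcal K$ for a single $C^\infty$-compact set $\mathcal K$ of nonzero analytic functions on $(\frac14,4)^s\times(-4,4)^{d-s}$.*

*Proof.* After multiplying by one monomial, we have a finite-dimensional space $\mathcal F$ of functions holomorphic near the closed unit polydisc. Let $l_\nu\in\mathcal F^*$ be the Taylor coefficient of $x^\nu$. By Cauchy's estimates, these functionals are bounded uniformly in $\nu$.

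The submodule of $\mathcal F^*[x]$ generated by the $l_\nu x^\nu$ is generated by those with $\nu$ in a finite set $\Sigma$. So each $l_\nu$ is a linear combination of the $l_{\nu'}$ with $\nu'\in\Sigma$ and $\nu'\le\nu$ coordinatewise. The coefficients can be taken bounded, because $\Sigma$ has finitely many subsets. With $\tau_i=4|\sigma_i|\le1/2$, we get
$$\sup_{|y_i|\le4}|f(\sigma y)|\le\sum_\nu|l_\nu(f)|\tau^\nu\ll\max_{\nu\in\Sigma}|l_\nu(f)|\tau^\nu.$$
For $f\neq0$, divide $f(\sigma y)$ by the last maximum. The resulting functions form a normal family. Every limit has a nonzero Taylor coefficient indexed by $\Sigma$. ∎

### 4.2. The local estimate

Let $O_\epsilon$ be the $\epsilon$-ball around $1$ in $G$, and fix an integer $l\ge1$. For $z=gz_0$, put
$$\Delta(z)=\sup\big\{|(g\mu_H)(\varphi)-m(\varphi)|:\ \varphi\text{ smooth},\ \operatorname{supp}\varphi\subset O_1\Gamma,\ \|\varphi\|_{C^l}\le1\big\}.$$
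Let $e(\mathcal B)\ll1$ be the average of $\Delta$ over $\mathcal B^*$.

Call a family of Borel sets $D\subset\mathcal B$ *regular* if, in the coordinates $y$, the $\epsilon$-neighbourhood of $\partial D$ has measure $O(\epsilon)$ uniformly for $\epsilon\le1$.

**Lemma 4.2.** *For regular $D\subset\mathcal B$,*
$$|N(D)-\operatorname{vol}D|\ll e(\mathcal B)^\delta\operatorname{vol}\mathcal B.$$

*Proof.* Put $D^+=\bigcup_{g\in O_\epsilon}gD$ and $D^-=\bigcap_{g\in O_\epsilon}gD$. For small $\epsilon$, (B2) gives $D^+\subset\mathcal B^*$ and $\operatorname{vol}(D^+\setminus D^-)\ll\epsilon\operatorname{vol}\mathcal B$. For $g\in O_\epsilon$,
$$\#(g\Gamma z_0\cap D^-)\le N(D)\le\#(g\Gamma z_0\cap D^+).$$
Integrate against a smooth probability density $\varphi$ supported in $O_\epsilon\Gamma$, with $\|\varphi\|_{C^l}\ll\epsilon^{-A}$. Unfolding gives
$$\int_X\#(g\Gamma z_0\cap D^\pm)\,\varphi(g\Gamma)\,dm=\int_{D^\pm}(g\mu_H)(\varphi)\,d\!\operatorname{vol}(gz_0).$$
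Hence $|N(D)-\operatorname{vol}D|\ll(\epsilon+\epsilon^{-A}e(\mathcal B))\operatorname{vol}\mathcal B$. Now optimize $\epsilon$. ∎

A semialgebraic set of bounded complexity splits into disjoint regular pieces, at most one in each box. To see this, remove from the region covered by each chart the regions covered by the earlier charts, and use half-open boxes. By quantifier elimination, each piece has bounded complexity in the coordinates $y$. Its boundary therefore lies in a hypersurface of bounded degree. The tube estimate of [Wo] gives regularity.

For large $T$, these pieces stay regular after intersection with $B_T$, for any norm. Boxes with $s=0$ lie inside $B_T$. If $s\ge1$ and $r$ was chosen small enough, then $\log\|z\|$ is uniformly Lipschitz in $y$ and decreases in $y_1$ at rate at least $1/4$.

## 5. Proofs of the counting theorems

### 5.1. Proof of Theorem 1

We first show that, for a suitable $l$,
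$$\Delta(z)\ll\|z\|^{-\kappa}.\tag{5.1}$$

In case (b), Benoist and Oh [BO, §1.2 and §11] prove that
$$|(g\mu_H)(\varphi)-m(\varphi)|\le c_\varphi\|gv_0\|^{-\kappa}$$
for all smooth compactly supported $\varphi$, with $\kappa$ independent of $\varphi$. By uniform boundedness, $c_\varphi\ll\|\varphi\|_{C^l}$ for some $l$ when the support lies in a fixed compact set. This is (5.1).

In case (a), let $E$ be as in Theorem 4. It suffices to show that $\|gv_0\|\ll\|gw\|^A$, uniformly in $0\ne w\in E_{\mathbb Z}^H$.

The identity component of the normalizer of $\mathbf H^\circ$ is a proper $\mathbb Q$-subgroup, so it equals $\mathbf H^\circ$. Hence $\mathfrak h$ contains its centralizer, and $\mathfrak g=\mathfrak h+[\mathfrak h,\mathfrak g]$. By Mostow's theorem, choose an inner product on $E$ for which $\mathfrak g$ and $\mathfrak h$ are stable under transposition. The functional $Y\mapsto\langle Yw,w\rangle$ vanishes on $\mathfrak h$ and on $[\mathfrak h,\mathfrak g]$, hence on $\mathfrak g$. By the real Kempf–Ness theorem [RS], the orbit $Gw$ is closed and
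$$\|gw\|\ge\|w\|\qquad(g\in G).\tag{5.2}$$

By maximality, the stabilizer of $w$ has identity component $\mathbf H^\circ$. So $gH\mapsto gw$ is proper. Using coordinate maximum norms, it follows that
$$\phi(w,M)=\max\{\|gv_0\|_\infty:\|gw\|_\infty\le M\}$$
exists for $M\ge\|w\|_\infty$.

The graph of $\phi$ is semialgebraic over $\mathbb Q$. So it is described by the signs of finitely many integer polynomials $P_i(w,M,y)$. Each fibre is a single point. Therefore $\phi(w,M)$ is a root of some $P_i(w,M,\cdot)$ that is not identically zero. For integral $w$ and $M$, this gives $\phi(w,M)\ll(\|w\|+M)^A$. By (5.2) we may take $M\asymp\|gw\|$. This proves (5.1).

Lemma 4.2 now gives, for regular $D\subset\mathcal B$ and a fixed $\delta\in(0,1)$,
$$|N(D)-\operatorname{vol}D|\ll t(\mathcal B)^{-\delta}\operatorname{vol}\mathcal B.\tag{5.3}$$
Taking $D=\mathcal B$ shows that every box with large $t(\mathcal B)$ contains a point of $\Gamma z_0$. Taking $D$ to be that point gives $\operatorname{vol}\mathcal B\gg t(\mathcal B)^\delta$. By (4.1), $a(\mathcal C)\ge\delta$ whenever the closure of $\mathcal C$ meets $V^\infty$.

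Choose $\eta$ with $\operatorname{vol}(\mathcal C^\eta\cap B_t)\ll t^{a(\mathcal C)+\delta/2}$. Sum (5.3) over the pieces of $\mathcal C\cap B_T$, grouping the boxes dyadically by $t(\mathcal B)$. By (4.1), the total error is
$$\ll\sum_{1\le 2^j\ll T}2^{j(a(\mathcal C)-\delta/2)}\ll T^{a(\mathcal C)-\delta/2}.$$

Suppose the norm is semialgebraic. By [CLR], the function $T\mapsto\operatorname{vol}(\mathcal C\cap B_T)$ is a polynomial in globally subanalytic functions and their logarithms. For large $T$ it is therefore a finite sum
$$\sum_jf_j(T)(\log T)^j,\tag{5.4}$$
where each $f_j$ is a convergent Puiseux series at infinity. No exponent exceeds $a(\mathcal C)$. This gives the stated expansion.

Finally, let $\xi\in V^\infty$. It is the limit of $\theta$ along a sequence converging to a boundary point $x^*$, within one orthant of one chart. On that orthant, $\theta$ is Lipschitz in $x$. Replace the vanishing boundary coordinates of $x^*$ by $\pm\epsilon$, with the signs of the orthant. This gives $z\in Z$ with
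$$\|\theta(z)-\xi\|\ll\epsilon,\qquad\epsilon^{-1}\ll\|z\|\ll\epsilon^{-A}.$$
In a box containing $z$, take a $y$-cube containing $z$ of side $t(\mathcal B)^{-\delta/(2d)}$. For small $\epsilon$, (5.3) shows that this cube contains a point of $\Gamma z_0$. That point has norm $O(\epsilon^{-A})$, and its direction is within $O(\epsilon^{\delta/(2d)})$ of $\xi$. Take $\epsilon$ to be a small power of $1/T$ and decrease $\delta$. ∎

### 5.2. Proof of Theorem 2

Here $Z=V$. Let $E$ be as in Theorem 4. For $w\in(\bigwedge E_{\mathbb Z})^H$, the map $gv_0\mapsto gw$ is regular and defined over $\mathbb Q$. The orbit is closed, and these $w$ form a finitely generated group. So there are $\ell$ and $n_0$ such that $n_0$ times any coordinate of any of these maps is an integer polynomial of degree at most $\ell$. Define
$$\operatorname{wid}\mathcal B=\inf_f\ \sup_{\mathcal B}|f|,$$
where $f$ runs over the integer polynomials of degree at most $\ell$ that are nonconstant on $V$.

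Let $w$ be a wedge of independent vectors in $E_{\mathbb Z}^H$. It is not $G$-fixed. Otherwise their span would be a nonzero submodule on which $L$, and hence $G$, acts trivially. Therefore
$$\sup_{gv_0\in\mathcal B}\|gw\|\gg\operatorname{wid}\mathcal B.$$

Suppose $\operatorname{wid}\mathcal B\ge1$. By Lemma 4.1, we may apply Lemma 2.1 on $\mathcal B^*$ to the maps $h(gv_0)=g|_{E^H}$, with $\rho\asymp(\operatorname{wid}\mathcal B)^{1/\dim E}$. It shows that $c_H(g,E)\ge\rho^{1/2}$ outside a proportion $O(\rho^{-\alpha/2})$ of $\mathcal B^*$. Theorem 4 then bounds $e(\mathcal B)$ by a negative power of the width. So, by Lemma 4.2, every regular $D\subset\mathcal B$ satisfies
$$|N(D)-\operatorname{vol}D|\ll(1+\operatorname{wid}\mathcal B)^{-\delta}\operatorname{vol}\mathcal B.\tag{5.5}$$
For boxes of width less than $1$, this follows from $e(\mathcal B)\ll1$.

Now let $D$ be as in the theorem, and let $M\ge1$ be an integer. By (4.1) and (5.5), the boxes of width at least $M$ contribute an error $O(M^{-\delta}\operatorname{vol}V_T)$.

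If $\operatorname{wid}\mathcal B<M$, some nonconstant integer polynomial $f$ of degree at most $\ell$ satisfies $|f|<M$ on $\mathcal B$. Up to a null set, $\mathcal B$ is then covered by $2M$ strips $\{0<f-j<1\}$ with $j\in\mathbb Z$. If $\mathcal B$ meets $D$, (4.1) gives
$$\operatorname{vol}\mathcal B\ll M\omega(T)\operatorname{vol}V_T.$$
By (B1) there are $O((\log T)^d)$ such boxes. Altogether,
$$|N(D)-\operatorname{vol}D|\ll\big(M^{-\delta}+M\omega(T)(\log T)^d\big)\operatorname{vol}V_T.$$
If $\omega(T)(\log T)^d\le1$, take $M=\lceil(\omega(T)(\log T)^d)^{-1/2}\rceil$. Otherwise use the bound $O(\operatorname{vol}V_T)$ given by (5.5) and (4.1). This proves the estimate.

For $\mathcal C=W$, the expansion (5.4) for a Euclidean norm gives $\operatorname{vol}B_{CT}\ll\operatorname{vol}B_T$ for large $T$. Thus (1) implies (2). Conversely, strips have bounded complexity and contain no integral points, so (2) implies (1). ∎

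### 5.3. Proof of Corollary 3

Let $\mathbf G=\mathrm{SL}_{nk}$ act by conjugation. The matrices being counted are exactly the integral points of the real conjugacy class $V$ of a diagonal matrix $A_0$, in which each root of $P$ occurs $k$ times. They form a nonempty finite union of $\mathrm{SL}_{nk}(\mathbb Z)$-orbits.

Put $\mathbb K=\mathbb Q[x]/(P)$. The stabilizer of each integral point is isomorphic to
$$\{h\in\operatorname{Res}_{\mathbb K/\mathbb Q}\mathrm{GL}_k:\ N_{\mathbb K/\mathbb Q}\det h=1\}.$$
This group is connected and has no $\mathbb Q$-characters. It satisfies (U) because $k\ge2$.

Let $\mathfrak n$ be the space of strictly upper block triangular matrices. It has dimension $a$. By the Iwasawa decomposition, the invariant measure on $V$ is a multiple of the image of Haar measure $do\,dY$ under
$$\mathrm{SO}_{nk}\times\mathfrak n\to V,\qquad(o,Y)\mapsto o(A_0+Y)o^{-1}.$$
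The image point has squared norm $\|A_0\|^2+\|Y\|^2$. So $\operatorname{vol}B_T$ is a positive multiple of $(T^2-\|A_0\|^2)^{a/2}$. It remains to verify condition (1) of Theorem 2.

Let $f$ be an integer polynomial of degree at most $\ell$. If $f$ is constant on $V$, its value is an integer and its strip is empty. Otherwise, expand $f(o(A_0+Y)o^{-1})$ as a polynomial in $Y$. Some nonconstant monomial has a coefficient that is a nonzero function of $o$. If not, $f$ would be bounded on $V$, hence constant along unipotent orbits, hence constant.

The suprema of these coefficient functions therefore define a norm on the polynomial functions of degree at most $\ell$ on $V$, modulo constants. The integer polynomials form a lattice in this space. So one of the coefficient functions has supremum $\gg1$, uniformly in $f$.

That function lies in a fixed finite-dimensional space of analytic functions on $\mathrm{SO}_{nk}$. By [BKM, Proposition 3.4], its absolute value is at least $T^{-1/2}$ outside a set of measure $O(T^{-\alpha})$. For the remaining $o$, the polynomial in $Y$ has supremum $\gg T^{1/2}$ on the ball $\|Y\|^2<T^2-\|A_0\|^2$. By [BKM, Lemma 3.2], it has absolute value at most $1$ only on a proportion $O(T^{-\alpha})$ of that ball.

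Hence $\omega(T)\ll T^{-\alpha}$. Apply Theorem 2 to each orbit and sum. ∎

## References

[BKM] V. Bernik, D. Kleinbock, G. Margulis, *Khintchine-type theorems on manifolds: the convergence case for standard and multiplicative versions*, IMRN (2001).

[BO] Y. Benoist, H. Oh, *Effective equidistribution of S-integral points on symmetric varieties*, Ann. Inst. Fourier 62 (2012).

[CHH] M. Cowling, U. Haagerup, R. Howe, *Almost $L^2$ matrix coefficients*, J. reine angew. Math. 387 (1988).

[Cl] L. Clozel, *Démonstration de la conjecture $\tau$*, Invent. Math. 151 (2003).

[CLR] G. Comte, J.-M. Lion, J.-P. Rolin, *Nature log-analytique du volume des sous-analytiques*, Illinois J. Math. 44 (2000).

[CT] A. Chambert-Loir, Y. Tschinkel, *Igusa integrals and volume asymptotics in analytic and adelic geometry*, Confluentes Math. 2 (2010).

[DRS] W. Duke, Z. Rudnick, P. Sarnak, *Density of integer points on affine homogeneous varieties*, Duke Math. J. 71 (1993).

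[ELMW] M. Einsiedler, E. Lindenstrauss, A. Mohammadi, A. Wieser, *Effective equidistribution of semisimple adelic periods and representations of quadratic forms*, arXiv:2503.21068.

[EM] A. Eskin, C. McMullen, *Mixing, counting, and equidistribution in Lie groups*, Duke Math. J. 71 (1993).

[EMMV] M. Einsiedler, G. Margulis, A. Mohammadi, A. Venkatesh, *Effective equidistribution and property $(\tau)$*, J. Amer. Math. Soc. 33 (2020).

[EMS] A. Eskin, S. Mozes, N. Shah, *Unipotent flows and counting lattice points on homogeneous varieties*, Ann. of Math. 143 (1996).

[EMV] M. Einsiedler, G. Margulis, A. Venkatesh, *Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces*, Invent. Math. 177 (2009).

[GN] A. Gorodnik, A. Nevo, *Counting lattice points*, J. reine angew. Math. 663 (2012).

[GOS] A. Gorodnik, H. Oh, N. Shah, *Integral points on symmetric varieties and Satake compactifications*, arXiv:math/0610497.

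[KM] D. Kleinbock, G. Margulis, *Flows on homogeneous spaces and Diophantine approximation on manifolds*, Ann. of Math. 148 (1998).

[Ko] J. Kollár, *Lectures on Resolution of Singularities*, Princeton University Press, 2007.

[KSS] B. Krötz, E. Sayag, H. Schlichtkrull, *The harmonic analysis of lattice counting on real spherical spaces*, Doc. Math. 21 (2016).

[RS] R. Richardson, P. Slodowy, *Minimum vectors for real reductive algebraic groups*, J. London Math. Soc. 42 (1990).

[Sa] P. Sarkar, *Effective equidistribution of translates of tori in arithmetic homogeneous spaces and applications*, arXiv:2506.06948.

[Wi] A. Wieser, *Effective equidistribution of orbits under semisimple groups on congruence quotients*, arXiv:2407.12760.

[Wo] R. Wongkew, *Volumes of tubular neighbourhoods of real algebraic varieties*, Pacific J. Math. 159 (1993).

[Z1] R. Zhang, *Counting integral points on some homogeneous varieties with large reductive stabilizers*, arXiv:2012.00178.

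[Z2] R. Zhang, *Asymptotics of integral points, equivariant compactifications and equidistributions for homogeneous spaces*, arXiv:2408.02325.
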